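# Open sets of conformal classes without constant Q-curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold of dimension $n$, and let $2\le k<n/2$. We construct a $C^k$-open, $C^{k-1,\alpha}$-dense set of metrics on $M$ whose conformal classes contain no metric of constant Q-curvature of order $2k$. In particular, the fourth-order Yamabe problem is not always solvable in classes of positive Yamabe constant. It fails in classes arbitrarily $C^{1,\alpha}$-close to the round sphere. The obstruction comes from a nonnegative element of the kernel of the flat GJMS operator, following an idea of Gover.

## 1. Introduction

Throughout, $M$ is closed and connected, metrics are smooth, and

$$2\le k<\frac n2,\qquad m=\frac{n-2k}{2},\qquad p=\frac{n+2k}{n-2k}.$$

Note that $mp=m+2k$. Let $P_g$ be the GJMS operator with leading part $(-\Delta_g)^k$ [GJMS]. It is formally self-adjoint [GZ], and for $k=2$ it is the Paneitz operator. The Q-curvature of order $2k$ is $Q_g=m^{-1}P_g1$. For $\hat g=u^{2/m}g$,

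$$P_gu=mQ_{\hat g}\,u^p. \tag{1.1}$$

The Yamabe problem for Q-curvature asks for $\hat g\in[g]$ with $Q_{\hat g}$ constant. Write $Y(g)$ for the usual Yamabe constant, and put

$$Y_{2k}(g)=\inf_{0\ne u\in H^k}\frac{\int uP_gu\,d\mu_g}{\|u\|_{L^{p+1}}^2}.$$

Let $Y_{2k}^+(g)$ be the same infimum over smooth positive functions.

### Previous results

For $k=2$ and $Y>0$, the following is known.

* If $Y_4>0$, the problem is solvable, and $Y_4=Y_4^+$. This combines work of Gursky–Malchiodi [GM], Hang–Yang [HY], Gursky–Hang–Lin [GHL] and, for the last dimension $n=5$, Li [Li].
* If $Y_4=0$, it is solvable, by Hang [Ha].
* If $Y_4<0$, Hang [Ha] obtains a conformal metric with positive scalar curvature and $Q<0$. This leaves open whether $Q$ can be made constant.

For $k=2$ and $Y<0$, counterexamples are known. Hang [Ha] reports, from his reference [Z], classes with $Y<0$ in dimensions $n\ge5$ that contain no metric with $Q>0$, $Q<0$ or $Q\equiv0$. (I rely on his account of that work.) The three results above show that this sign obstruction cannot occur when $Y>0$.

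For general $k<n/2$, existence is known under positivity hypotheses, notably coercivity of $P_g$ together with positivity of its Green function [MV, MN]. In the critical dimension $n=2k$, existence holds under generic hypotheses, without any positivity assumption [DM, Nd].

Two questions therefore remain. Is the fourth-order problem always solvable when $Y>0$? For $n>2k$, is the problem at least generically solvable? We answer both negatively.

### New results

**Theorem 1.1.** Let $2\le k<n/2$, let $M$ be any closed connected $n$-manifold, and let $\Lambda\ge1$. There is a set $\mathcal U_\Lambda$ of metrics on $M$, open in the $C^k$ topology and dense in the $C^{k-1,\alpha}$ topology for every $\alpha<1$, such that each $g\in\mathcal U_\Lambda$ has the following properties.

* **(a)** $\ker P_g=0$, and $[g]$ contains a metric with $Q<0$ everywhere.
* **(b)** No metric in $[g]$ has $Q\ge0$ everywhere.
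* **(c)** Every metric in $[g]$ with $Q<0$ satisfies $\max|Q|>\Lambda\min|Q|$.
* **(d)** $Y_{2k}(g)<Y_{2k}^+(g)<0$.

In particular, $[g]$ contains no metric of constant Q-curvature.

**Corollary 1.2.** If $M$ admits positive scalar curvature, it carries a nonempty open set of conformal classes with $Y>0$ and no metric of constant Q-curvature. On $S^n$, such classes occur arbitrarily $C^{k-1,\alpha}$-close to the round one, with Yamabe constant arbitrarily close to the round value.

For $k=2$ the regularity is sharp: every metric $C^2$-close to the round metric is conformal to one of constant Q-curvature (see §5). Corollary 1.2 also contradicts the existence assertion of the preprint arXiv:1110.4615. Our results say nothing about $n\le 2k$, or about classes in which $P_g$ is coercive.

### The idea

Gover [Go] observed, in dimension $n=2k$, that pairing the prescription equation with $\ker P$ forbids certain Q-curvatures, and that a kernel element of one sign can forbid constants. The pairing was extended to other orders in [CGJP].

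A kernel on $M$ need not survive a perturbation of the metric, so we use the kernel of the blown-up operator instead. On $\mathbb R^n=\{(x',y)\}$, the function $y^2$ is nonnegative and lies in the kernel of $(-\Delta)^k$, precisely because $k\ge2$. Pairing it with

$$(-\Delta)^ku-Vu+u^p=0$$

formally gives $\int y^2u^p=\int y^2Vu$. In §3 we construct a potential $V\ge0$, concentrated near $\{y=0\}$, for which a cut-off version of this identity is impossible.

In §4 we show that small, rapid oscillations of a metric act on $P_g$ by subtracting a prescribed positive potential. This step is in the spirit of Nash's corrugations and of Lohkamp's flexibility theorem for scalar curvature [Lo]. In §5 we combine the two constructions.

## 2. Nonnegative solutions

Fix $\Lambda\ge1$. Put $D=(-\Delta)^k$ on $\mathbb R^n$, and let $\Gamma(x)=c_{n,k}|x|^{2k-n}>0$ be its fundamental solution.

Call a linear differential operator $A$ with smooth real coefficients *admissible* if it has the same principal part as $(-\Delta_g)^k$ for some metric $g$. A *solution for $A$* is a pair $(u,b)$, with $b$ measurable, such that in the sense of distributions

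$$Au+bu^p=0,\qquad 0\le u\in L^{p+1}_{\rm loc},\quad u\not\equiv0,\quad 1\le b\le\Lambda .$$

A *null solution for $A$* is a function $u\ge0$, $u\not\equiv0$, with $Au=0$. Both terms thus include nonnegativity and nontriviality.

**Lemma 2.1.** Let $A$ be admissible on a connected open set $\Omega\subset\mathbb R^n$. Let $K\subset\Omega$ be compact and $B\Subset\Omega$ a ball. Solutions and null solutions lie in $W^{2k,q}_{\rm loc}$ for all $q<\infty$, and satisfy

$$\|u\|_{C^1(K)}\le C\int_Bu. \tag{2.1}$$

In particular, they cannot vanish on a nonempty open set. Solutions also satisfy $\sup_Ku\le C$. The constants are independent of $(u,b)$, and are uniform along sequences of admissible operators converging in $C^\infty_{\rm loc}$ to an admissible operator.

*Proof.* **Step 1.** For solutions we use the test function method of [MP]. Let $0\le\zeta\le1$ be a cutoff, and choose $N$ with $(N-2k)p\ge N$. Then

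$$\int u^p\zeta^N\le\int u\,|A^*\zeta^N|\le C\int u\,\zeta^{N-2k}\le C\Big(\int u^p\zeta^N\Big)^{1/p}.$$

Hence $u$ is bounded in $L^p_{\rm loc}$.

**Step 2.** In both cases $Au\le0$, and $u\in W^{2k,(p+1)/p}_{\rm loc}$ by elliptic regularity. Freeze the principal part of $A$ at $x$, take its positive homogeneous fundamental solution with pole $x$, and multiply by a nonnegative cutoff supported in a small ball $B_r(x)$ and equal to $1$ near $x$. The resulting function $E_x\ge0$ satisfies

$$A^*E_x=\delta_x+R_x,\qquad |R_x(z)|\le C|x-z|^{1-n}\mathbf 1_{B_r(x)}(z).$$

The identity $u(x)=\int E_xAu-\int R_xu$ holds for smooth functions. By approximation it holds almost everywhere for $u\in W^{2k,1}_{\rm loc}$. Therefore

$$u(x)\le C\int_{B_r(x)}|x-z|^{1-n}u(z)\,dz .$$

The $(n+1)$-fold convolution power of $|x|^{1-n}\mathbf 1_{B_r}$ is bounded, by Young's inequality. Iterating, with $r$ small, gives $\sup_Ku\le C\int_{K'}u$ for any compact neighbourhood $K'\subset\Omega$ of $K$.

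With Step 1, this proves $\sup_Ku\le C$ for solutions. So in both cases $Au+cu=0$, where $c=bu^{p-1}$ or $c=0$ is locally bounded independently of $u$.

**Step 3.** Let $\overline{B_R(x_0)}\subset\Omega$ and $0<r<R'<R$. Put $\psi=R^2-|x-x_0|^2$ and $w=\psi_+^N$, with $N>2k$. Uniformly on $B_R(x_0)$,

$$(-1)^k(A^*+c)w=N^{2k}\psi^{N-2k}\big(|d\psi|_g^{2k}+O(N^{-1})\big).$$

For large $N$, the bracket has a positive lower bound outside $B_r(x_0)$. Since $\int u(A^*+c)w=0$ and $u\ge0$, we obtain

$$\int_{B_{R'}(x_0)}u\le C\int_{B_r(x_0)}u.$$

Chains of balls give $\int_{K'}u\le C\int_Bu$. Step 2 and the interior $W^{2k,q}$ estimates for $Au=-cu$ now give (2.1). ∎

**Lemma 2.2.** Let $A_j$ be admissible on $B_{R_j}$, with $R_j\to\infty$. Suppose $A_j\to A$ in $C^\infty_{\rm loc}$, where $A$ is admissible and has no null solution on $\mathbb R^n$.

1. For large $j$, $A_j$ has no null solution on $B_{R_j}$.
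2. Any sequence of solutions $(u_j,b_j)$ for $A_j$ on $B_{R_j}$ has a subsequence converging to a solution $(u,b)$ for $A$ on $\mathbb R^n$. The convergence is locally uniform for $u_j$ and weak-$*$ for $b_j$.

*Proof.* Let $u_j$ be solutions or null solutions, and put $t_j=\int_{B_1}u_j>0$. By (2.1), a subsequence of $v_j=u_j/t_j$ converges locally uniformly to some $v\ge0$ with $\int_{B_1}v=1$. For null solutions we get $Av=0$, which is excluded.

For solutions, $t_j$ is bounded and $A_jv_j+t_j^{p-1}b_jv_j^p=0$. If $t_j\to0$ along a subsequence, then again $Av=0$. So we may assume $t_j\to t>0$ and $b_j\rightharpoonup b$. Then $(tv,b)$ is a solution. ∎

The equation $Du+bu^p=0$ is invariant under $u\mapsto r^mu(x+r\,\cdot)$, with $b$ rescaled accordingly. By Lemma 2.1, every solution for $D$ on $B_r(x)$ therefore satisfies

$$u(x)\le C(n,k,\Lambda)\,r^{-m}. \tag{2.2}$$

**Lemma 2.3.** Let $0\le W\in C_c^\infty(\mathbb R^n)$.

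1. A null solution for $D-W$ on $\mathbb R^n$ has the form $v=h+\Gamma*(Wv)$, where $h$ is a polynomial of degree at most $2k-2$.
2. A solution for $D-W$ on $\mathbb R^n$ is bounded, and satisfies
$$u=\Gamma*(Wu-bu^p),\qquad \int bu^p\le\int Wu .$$

*Proof.* We recall the classical Liouville argument. If $Dh=0$ and $h\ge0$, Pizzetti's formula shows that the mean of $h$ over $B_R$ is $O(R^{2k-2})$. Interior estimates then give $\nabla^{2k-1}h=0$. The same conclusion follows if $h$ is only bounded below. Applying this to $h=v-\Gamma*(Wv)$ proves (1).

For (2), estimate (2.2) gives $u=O(|x|^{-m})$, and hence $u^p=O(|x|^{-m-2k})$. Since $2k<m+2k<n$, the convolution $\Gamma*(bu^p)$ converges and is $O(|x|^{-m})$. Thus $u-\Gamma*(Wu-bu^p)$ is annihilated by $D$ and tends to zero at infinity, so it vanishes.

In particular, $\Gamma*(bu^p)\le\Gamma*(Wu)$. Divide by $\Gamma(x)$, let $|x|\to\infty$, and apply Fatou's lemma. ∎

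## 3. The Euclidean obstruction

Write $x=(x',y)\in\mathbb R^{n-1}\times\mathbb R$.

**Lemma 3.1.** There is $0\le W\in C_c^\infty(\mathbb R^n)$ such that $D-W$ has no null solution on $\mathbb R^n$, and every solution for $D-W$ on $\mathbb R^n$ satisfies

$$\int y^2\,(bu^p-Wu)>0 .$$

*Proof.* **Construction.** Choose smooth nonnegative functions $\varphi(x')$ and $\theta(y)$, each of integral one and supported in the unit ball. For $0<\eta\le1$ and $\ell>2$, put

$$\sigma_i(x)=\varphi(x'-i\ell e_1)\,\eta^{-1}\theta(y/\eta),\qquad
\sigma=\sum_{i=0}^{2k-1}(-1)^i\binom{2k-1}{i}\sigma_i,\qquad f=\Gamma*\sigma .$$

Since $\sigma$ is a finite difference of order $2k-1$,

$$\int\sigma h=0\quad\text{for every polynomial $h$ of degree at most }2k-2. \tag{3.1}$$

On $\operatorname{supp}\sigma_i$ we have $\Gamma*\sigma_i\ge c_{n,k}3^{2k-n}$, while $\Gamma*\sigma_j\le c_{n,k}(\ell-2)^{2k-n}$ for $j\ne i$. We can therefore fix $\ell$ and $c_0>0$, independently of $\eta$, so that $f\ge c_0$ on the support of the positive part $\sigma^+$. The $\sigma_i$ have disjoint supports, so $\sigma^+$ is smooth. Define $W=2\sigma^+/c_0$. Then

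$$fW-\sigma\ \ge\ \sigma^+=\tfrac12c_0W. \tag{3.2}$$

We choose $\eta$ at the end of the proof. All constants below are independent of it.

For $0<a<n-1$, the inequality $|x-z|\ge|x'-z'|$ gives

$$\int_{B_r(x)}|x-z|^{-a}|\sigma(z)|\,dz\le Cr^{n-1-a}. \tag{3.3}$$

We also have $\|\sigma\|_{L^1}\le C$. Taking $a=n-2k$ and $a=n-2k+1$, we obtain

$$|f|\le C,\qquad |\nabla(\Gamma*W)|\le C. \tag{3.4}$$

**There is no null solution.** Suppose $v=h+\Gamma*(Wv)$ is one. By (3.1), $\int\sigma v=\int fWv$. Then (3.2) forces $Wv=0$. So $v$ vanishes on an open set, contradicting Lemma 2.1.

**Solutions are not small.** Let $(u,b)$ be a solution, and put $I=\int Wu>0$. Lemma 2.3 gives $\int\sigma u=\int f(Wu-bu^p)$. By (3.2) and (3.4),

$$\tfrac12c_0I\le\int fbu^p\le C\int u^p. \tag{3.5}$$

Next, by (3.3),

$$u\le\Gamma*(Wu)\le Cr^{2k-1}\|u\|_\infty+Cr^{2k-n}I .$$

Fixing $r$ small yields $\|u\|_\infty\le CI$. Since $W$ is supported in a fixed ball, it follows that $u\le CI(1+|x|)^{2k-n}$. Hence $\int u^p\le CI^p$. Comparing with (3.5) gives

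$$I\ge c>0. \tag{3.6}$$

**Solutions have mass away from the hyperplane.** Put $F=Wu-bu^p$, so that $\|F\|_{L^1}\le2I$. For $t\ge0$, (3.4) gives

$$\int W(x)\,u(x+te_n)\,dx=\int(\Gamma*W)(z-te_n)F(z)\,dz\ \ge\ I-CtI .$$

Fix $t_0\in(0,1)$ with $Ct_0\le\frac12$, and assume $\eta\le t_0/4$. Integrating over $t\in[t_0/2,t_0]$ gives

$$\frac{t_0I}{4}\le\int \widetilde W u,\qquad \widetilde W(x)=\int_{t_0/2}^{t_0}W(x-te_n)\,dt .$$

The function $\widetilde W$ is bounded independently of $\eta$. It is supported in a fixed bounded subset of $\{y\ge t_0/4\}$. Hölder's inequality therefore gives $I^p\le C\int y^2u^p$. By (3.6),

$$\int y^2bu^p\ge c_1I,$$

with $c_1>0$ independent of $\eta$ and of $(u,b)$. On the other hand, $\int y^2Wu\le\eta^2I$. Choose $\eta\le t_0/4$ with $\eta^2<c_1$. ∎

Fix this $W$. We next localize its properties.

**Lemma 3.2.** There are $R_0,\delta>0$, with $\operatorname{supp}W\subset B_{R_0}$, such that $D-W$ has no null solution on $B_{R_0}$, and every solution for $D-W$ on $B_{R_0}$ satisfies

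$$\int_{B_{R_0}}y^2(bu^p-Wu)\ge\delta .$$

*Proof.* The first assertion holds for all large radii, by Lemma 2.2(1). Suppose the second fails for $(R_0,\delta)=(j,1/j)$ for infinitely many $j$. By Lemma 2.2(2), a subsequence of the offending solutions converges to a solution $(u,b)$ on $\mathbb R^n$.

The integrands are nonnegative outside $\operatorname{supp}W$. Hence $\int_{B_R}y^2(bu^p-Wu)\le0$ for every large $R$. Letting $R\to\infty$ contradicts Lemma 3.1. ∎

**Proposition 3.3.** There is $0\le V_*\in C_c^\infty(\mathbb R^n)$ such that $D-V_*$ has neither a solution nor a null solution on $\mathbb R^n$.

*Proof.* For a large integer $N$, let

$$Z=\big\{(2R_0\nu,0):\nu\in\{1,\dots,N\}^{n-1}\big\},\qquad V_*=\sum_{z\in Z}W(\cdot-z).$$

The balls $B_{R_0}(z)$ are disjoint and lie in $B_R$, where $R=CN$. By Lemma 2.1, a solution or null solution on $\mathbb R^n$ is nontrivial on each of these balls. So Lemma 3.2 excludes null solutions.

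Suppose $(u,b)$ is a solution. Take $0\le\zeta\in C_c^\infty(B_3)$ with $\zeta=1$ on $B_2$, and test the equation with $w=y^2\zeta(x/R)$. Translation by $z\in Z$ preserves $y$, so Lemma 3.2 gives

$$\delta N^{n-1}\le\int w\,(bu^p-V_*u)=-\int u\,Dw .$$

Because $Dy^2=0$, the function $Dw$ is supported in $\{2R\le|x|\le3R\}$. There $|Dw|\le CR^{2-2k}$, and $u\le CR^{-m}$ by (2.2). Thus

$$\delta N^{n-1}\le CR^{\,n+2-2k-m}\le C'N^{m+2},$$

with $C'$ independent of $N$. Since $m+2\le n/2<n-1$, this is impossible for large $N$. ∎

## 4. Producing potentials by oscillating the metric

Define Sobolev norms on $M$ using a fixed background metric. For a bilinear form $\mathcal B$ on $C^\infty(M)$, put

$$\|\mathcal B\|=\max_{q\in\{2,\,2n\}}\ \sup_{u,v\ne0}\frac{|\mathcal B(u,v)|}{\|u\|_{W^{k,q}}\|v\|_{W^{k,q'}}},\qquad \frac1q+\frac1{q'}=1 .$$

We use the symmetric forms

$$\mathcal B_{g,V}(u,v)=\int v\,(P_g-V)u\,d\mu_g,\qquad \mathcal B_g=\mathcal B_{g,0}.$$

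The operator $P_g$ is natural and homogeneous of order $2k$. In coordinates, $P_gu$ is therefore a universal finite sum of terms

$$F(g)\,\partial^{\beta_1}g\cdots\partial^{\beta_r}g\;\partial^\gamma u,\qquad |\beta_1|+\dots+|\beta_r|+|\gamma|=2k. \tag{4.1}$$

Here $F$ is a smooth function of the matrix $g$, and component indices are suppressed.

**Lemma 4.1.** The map $g\mapsto\mathcal B_g$ is continuous for the $C^k$ topology.

*Proof.* Localize $v$ by a partition of unity. At most one factor in (4.1) carries more than $k$ derivatives. If one carries $k+l$, the others carry $k-l$ in total, and we integrate by parts $l$ times. Afterwards $g$, $u$ and $v$ each appear with at most $k$ derivatives. Hölder's inequality finishes the proof. ∎

**Lemma 4.2.** For $s=s(z_1)$, let

$$G_s=dz_1^2+e^{s}dz_2^2+e^{-s}dz_3^2+dz_4^2+\dots+dz_n^2 .$$

Then $P_{G_s}1$ is even in $s$. For $s=\varepsilon\cos z_1$, its mean over a period is $-\kappa\varepsilon^2+O(\varepsilon^3)$, where $\kappa=\kappa(n,k)>0$.

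*Proof.* Exchanging $z_2$ and $z_3$ proves evenness.

For the second claim we use the ambient construction ([FG, Chapter 3], [GJMS]), in the following form. Primes denote $\partial_\rho$. The ambient metric of $g$ is $2\rho\,dt^2+2t\,dt\,d\rho+t^2g_\rho$, with $g_0=g$. Put $\tau=\operatorname{tr}_{g_\rho}g_\rho'$. Since $k<n/2$,

$$\rho g_\rho''-\rho\, g_\rho'g_\rho^{-1}g_\rho'+\tfrac12\rho\tau g_\rho'-(\tfrac n2-1)g_\rho'-\tfrac12\tau g_\rho+\operatorname{Ric}(g_\rho)=O(\rho^k), \tag{4.2}$$

$$\tau'=-\tfrac12|g_\rho'|^2_{g_\rho}+O(\rho^{k-1}). \tag{4.3}$$

Equation (4.2) determines $g_\rho$ recursively through order $\rho^k$. The ambient Laplacian of $t^{-m}\psi$ is $t^{-m-2}T\psi$, where

$$T\psi=-2\rho\psi''+(2k-2-\rho\tau)\psi'+\Delta_{g_\rho}\psi-\tfrac m2\tau\psi .$$

Given $u$, there is a unique $\psi=\sum_{j<k}\psi_j\rho^j$ with $\psi_0=u$ and $T\psi=O(\rho^{k-1})$. Then

$$P_gu=-2^{k-1}((k-1)!)^2\,[\rho^{k-1}]\,T\psi, \tag{4.4}$$

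where $[\rho^j]$ denotes a Taylor coefficient. The constant is fixed by the flat case, in which $2(j+1)(k-1-j)\psi_{j+1}=-\Delta\psi_j$.

Apply this to $g=G_{\varepsilon\cos z_1}$. The tensor $h=\cos z_1\,(dz_2^2-dz_3^2)$ is trace-free and divergence-free. Its linearized Ricci tensor is thus $-\frac12\Delta h=\frac12h$. Linearizing (4.2) gives, through order $\rho^k$,

$$g_\rho=|dz|^2+\varepsilon\phi(\rho)h+O(\varepsilon^2),$$

where

$$\phi=\sum_{j\le k}\phi_j\rho^j,\qquad \phi_0=1,\qquad \phi_{j+1}=\frac{\phi_j}{(j+1)(n-2j-2)} .$$

All these coefficients are positive, because $2k<n$. Hence $d:=[\rho^{k-2}](\phi')^2>0$.

As $h$ is trace-free, $\tau=O(\varepsilon^2)$ through order $\rho^{k-1}$. By (4.3),

$$[\rho^{k-1}]\tau=-\frac{d}{k-1}\,\varepsilon^2\cos^2z_1+O(\varepsilon^3).$$

For $u=1$, the recursion gives $\psi=1+O(\varepsilon^2)$. Therefore

$$[\rho^{k-1}]T\psi=\partial_{z_1}^2\psi_{k-1}+\frac{md}{2(k-1)}\,\varepsilon^2\cos^2z_1+O(\varepsilon^3).$$

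The first term has mean zero by periodicity, and the second has positive mean. The claim follows from (4.4). ∎

As a check, for $k=2$ this gives $\kappa=m/(2(n-2)^2)$. The same value follows directly from $Q=-\Delta J-2|A|^2+\frac n2J^2$, where $A$ is the Schouten tensor and $J$ its trace.

**Lemma 4.3.** Let $g$ be a metric, $U$ a coordinate ball, and $a\in C_c^\infty(U)$. Put $V=\kappa a^2|dx^1|_g^{2k}$. There are metrics $g_t$ with $d\mu_{g_t}=d\mu_g$ such that, as $t\to\infty$,

$$\|g_t-g\|_{C^{k-1,\alpha}}=O(t^{\alpha-1}),\qquad \|\mathcal B_{g_t}-\mathcal B_{g,V}\|=O(t^{-1}).$$

*Proof.* Choose an orthonormal coframe $\omega_1,\dots,\omega_n$ on $U$ with $\omega_1=dx^1/|dx^1|_g$. For $s\in C_c^\infty(U)$, define

$$g[s]=\omega_1^2+e^s\omega_2^2+e^{-s}\omega_3^2+\omega_4^2+\dots+\omega_n^2,$$

extended by $g$ outside $U$. Let $g_t=g[s_t]$, where $s_t=t^{-k}a(x)\cos(tx^1)$. The volume identity and the Hölder estimate are immediate. Note that $\partial^\beta s_t=O(t^{j-k})$ if $\partial^\beta$ contains $\partial_1$ exactly $j$ times.

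By (4.1) and Taylor's formula, $(P_{g[s]}-P_g)u$ is a finite sum of terms

$$c(x,s)\,\partial^{\beta_1}s\cdots\partial^{\beta_r}s\;\partial^\gamma u,\qquad r\ge1,\quad \sum|\beta_i|+|\gamma|\le2k .$$

Here $\beta_i=0$ is allowed, and $c$ is independent of $s$ when $r\le2$.

*Freezing coefficients.* Consider the terms with $\gamma=0$ in which all $2k$ derivatives are $\partial_1$ and fall on $s$. By (4.1), their coefficients at $x$ involve no derivatives of the coframe. They can therefore be computed with the coframe frozen at $x$ and with $s=s(x^1)$. The metric is then $G_s$, in linear coordinates with $z_1=x^1/|dx^1|_g(x)$. Lemma 4.2 gives two facts.

* **(i)** The linear part of $s\mapsto P_{g[s]}1$ has no $\partial_1^{2k}s$ term.
* **(ii)** If its quadratic terms of this type are $\sum_iq_i(x)\,\partial_1^is\,\partial_1^{2k-i}s$, then, for some smooth $\tilde q$,
$$\sum_iq_i(x)\cos^{(i)}\vartheta\,\cos^{(2k-i)}\vartheta=-\kappa|dx^1|_g^{2k}+\tilde q(x)\cos2\vartheta .$$

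Call a form *negligible* if its norm is $O(t^{-1})$.

*Terms with $r\ge2$.* The coefficient of $\partial^\gamma u$ is $O(t^{(2-r)k-|\gamma|})$, and each further derivative of it costs at most a factor $t$. If $|\gamma|>k$, move $|\gamma|-k$ derivatives off $u$. The resulting form has norm $O(t^{-k})$.

If $|\gamma|\le k$, the term is negligible unless $r=2$, $\gamma=0$, and $2k$ derivatives fall on the cosines. By (ii), these remaining terms contribute

$$\int\big(-V+a^2\tilde q\cos(2tx^1)\big)uv\,d\mu_g .$$

One integration by parts shows that the oscillating part is negligible.

*Terms with $r=1$.* Integrate by parts to write their sum as $\int s\,S(u,v)\,dx$, where

$$S(u,v)=\sum_{|\gamma|+|\nu|\le2k}c_{\gamma\nu}(x)\,\partial^\gamma u\,\partial^\nu v .$$

This is the linearization of the symmetric form $\mathcal B_{g[s]}$, and $s$ is arbitrary, so $S$ is symmetric. Setting $u=1$ and using (i) shows that $u\,\partial_1^{2k}v$ has coefficient zero. By symmetry, so does $v\,\partial_1^{2k}u$.

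Now put $s=s_t$. Terms with $|\gamma|,|\nu|\le k$ are negligible. If $|\gamma|>k$, move $|\gamma|-k$ derivatives off $u$. When $|\gamma|=2k$, include among them a derivative other than $\partial_1$, which is possible by the previous paragraph. Afterwards $u$ and $v$ carry at most $k$ derivatives each, and $s_t$ carries $\partial_1$ at most $k-1$ times. So the term is negligible. The case $|\nu|>k$ is the same. ∎

**Proposition 4.4.** Let $g$ be a metric, $V$ a smooth positive function, $\alpha\in(0,1)$ and $\varepsilon>0$. There is a metric $\tilde g$ with

$$d\mu_{\tilde g}=d\mu_g,\qquad \|\tilde g-g\|_{C^{k-1,\alpha}}<\varepsilon,\qquad \|\mathcal B_{\tilde g}-\mathcal B_{g,V}\|<\varepsilon .$$

*Proof.* Choose smooth functions $\chi_1,\dots,\chi_N$, supported in coordinate balls, with $\sum\chi_i^2=1$. Start with $g^{(0)}=g$. Obtain $g^{(i)}$ from $g^{(i-1)}$ by Lemma 4.3, using

$$a=\chi_i\,(V/\kappa)^{1/2}\,|dx^1|_{g^{(i-1)}}^{-k},$$

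and taking $t$ so large that both errors are below $\varepsilon/N$. The volume form never changes, and the $i$-th step subtracts the potential $\chi_i^2V$. Take $\tilde g=g^{(N)}$. ∎

## 5. Proof of the main results

Solutions on $M$ are defined as in §2.

**Lemma 5.1.** For every metric $g$ there is a smooth $V>0$ such that $L=P_g-V$ is invertible, satisfies $L1<0$, and has no solution on $M$.

*Proof.* Fix $K>\max(0,\max P_g1)$, and a chart with $g_{ij}(0)=\delta_{ij}$. With $V_*$ from Proposition 3.3 and $\varepsilon$ small, put

$$V_\varepsilon=K_\varepsilon+\varepsilon^{-2k}V_*(x/\varepsilon).$$

Since the spectrum is discrete, we can choose the constant $K_\varepsilon\in[K,K+1]$ so that $P_g-V_\varepsilon$ is invertible. Clearly $(P_g-V_\varepsilon)1<0$.

Suppose there are solutions $(u_\varepsilon,b_\varepsilon)$ along a sequence $\varepsilon\to0$. By Lemma 2.1 and connectedness, they are nontrivial in the chart. Put $g^\varepsilon=g_{ij}(\varepsilon x)\,dx^idx^j$. Then $(\varepsilon^mu_\varepsilon(\varepsilon x),\,b_\varepsilon(\varepsilon x))$ is a solution for

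$$P_{g^\varepsilon}-\varepsilon^{2k}K_\varepsilon-V_*$$

on a ball of radius comparable to $1/\varepsilon$. These operators converge to $D-V_*$ in $C^\infty_{\rm loc}$. Lemma 2.2 now contradicts Proposition 3.3. ∎

Call a metric $\tilde g$ *obstructed* if $\ker P_{\tilde g}=0$, some smooth $f>0$ satisfies $P_{\tilde g}f<0$, and there is no solution for $P_{\tilde g}$ on $M$.

**Lemma 5.2.** Let $g$ and $V$ be as in Lemma 5.1. There is $\delta>0$ such that every metric $\tilde g$ with

$$\|\mathcal B_{\tilde g}-\mathcal B_{g,V}\|<\delta,\qquad \|d\mu_{\tilde g}/d\mu_g-1\|_\infty<\delta \tag{5.1}$$

is obstructed.

*Proof.* Let $g_j$ be a sequence for which both quantities tend to zero. It suffices to show that $g_j$ is obstructed for large $j$.

Put $J_j=d\mu_{g_j}/d\mu_g$ and $L_j=J_jP_{g_j}$. For $q\in\{2,2n\}$ we have $L_j\to L$ in norm, as operators $W^{k,q}\to W^{-k,q}$. By elliptic theory, $L$ is an isomorphism between these spaces. So for large $j$ the same holds for $L_j$, and $L_j^{-1}\to L^{-1}$ in norm. In particular $\ker P_{g_j}=0$.

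The smooth functions $f_j=L_j^{-1}(L1)$ converge to $1$ in $W^{k,2n}\subset C^0$. Hence, for large $j$, we have $f_j>0$ and $P_{g_j}f_j=J_j^{-1}L1<0$.

Suppose finally that there are solutions $(u_j,b_j)$ for $P_{g_j}$ along a subsequence. Then

$$L_ju_j+J_jb_ju_j^p=0. \tag{5.2}$$

Pair this with $u_j$. Gårding's inequality for $L$ and the norm convergence give

$$c\|u_j\|_{H^k}^2+\tfrac12\|u_j\|_{L^{p+1}}^{p+1}\le C\|u_j\|_{L^2}^2\le C'\|u_j\|_{L^{p+1}}^2. \tag{5.3}$$

Thus $u_j$ is bounded in $H^k$.

Next, (5.2), the uniform bound on $L_j^{-1}$, and the embedding $H^k\subset L^{p+1}$ give

$$\|u_j\|_{H^k}\le C\|u_j^p\|_{L^{(p+1)/p}}\le C\|u_j\|_{H^k}^p .$$

So $\|u_j\|_{H^k}$ has a positive lower bound. By (5.3), so does $\|u_j\|_{L^2}$.

Pass to a subsequence such that $u_j\to u$ weakly in $H^k$ and strongly in $L^2$ and $L^p$, and $b_j\to b$ weak-$*$. Then $u\ge0$, $u\not\equiv0$, and $Lu+bu^p=0$. This contradicts Lemma 5.1. ∎

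**Proof of Theorem 1.1.** Let $\mathcal U_\Lambda$ be the $C^k$-interior of the set of obstructed metrics. Given any $g$, choose $V$ and $\delta$ by Lemmas 5.1 and 5.2. The set defined by (5.1) is $C^k$-open by Lemma 4.1, so it lies in $\mathcal U_\Lambda$. By Proposition 4.4, it contains metrics arbitrarily $C^{k-1,\alpha}$-close to $g$. This proves density.

Now let $g$ be obstructed, with $f>0$ and $P_gf<0$.

(a) The kernel is trivial by definition, and $f^{2/m}g$ has negative Q-curvature by (1.1).

(b) If $u>0$ and $P_gu\ge0$, then $0\le\int fP_gu=\int uP_gf<0$, which is absurd.

(c) Suppose $\hat g=u^{2/m}g$ has $Q_{\hat g}<0$ and $\max|Q_{\hat g}|\le\Lambda\min|Q_{\hat g}|$. Rescale $\hat g$ so that $m\min|Q_{\hat g}|=1$. By (1.1), $(u,-mQ_{\hat g})$ is then a solution for $P_g$, a contradiction.

(d) Testing with $f$ gives $Y_{2k}^+<0$. Suppose $Y_{2k}=Y_{2k}^+$. Then $Y_{2k}$ has a minimizing sequence of positive functions of unit $L^{p+1}$ norm. It is bounded in $H^k$ by Gårding's inequality. A weak limit $u\ge0$ satisfies

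$$\mathcal B_g(u,u)\le Y_{2k}<0,\qquad \|u\|_{L^{p+1}}\le1.$$

Hence $u$ is a minimizer of unit norm, and $P_gu=Y_{2k}u^p$. A positive multiple of $u$ is a solution with $b=1$, a contradiction. ∎

**Proof of Corollary 1.2.** The proof of Lemma 4.1 also applies with $k=1$. It shows that the quadratic form $E_g$ of the conformal Laplacian on $H^1$ depends continuously on $g\in C^1$. Since

$$\|u\|_{H^1}^2\le C\big(E_g(u)+C\|u\|_{L^{2n/(n-2)}}^2\big),$$

the Yamabe constant is $C^1$-continuous. As $k\ge2$, metrics of $\mathcal U_1$ that are $C^{k-1,\alpha}$-close to $g$ have Yamabe constant close to $Y(g)$. Apply this to a metric of positive scalar curvature, and in particular to the round sphere. ∎

**Sharpness for $k=2$.** The round Paneitz operator is coercive. By Lemma 4.1, every metric sufficiently $C^2$-close to the round one has $Y_4>0$, and it also has $Y>0$. Its conformal class therefore contains a metric of constant Q-curvature [Li, Corollary 1.3]. So $C^{1,\alpha}$-density cannot be improved to $C^2$-density.
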